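\documentclass{amsart}
\usepackage{amssymb,amsmath}

\DeclareMathOperator{\hrm}{h}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}

\begin{document}

\title[Primitive Divisors in Arbitrary Degree]{Primitive Divisors in Number Fields\\ of Arbitrary Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\gamma$ be an algebraic number of degree $d$ that is neither zero nor a
root of unity. We show that $\gamma^n-1$ has a primitive divisor whenever
$n \geq 10^8 d^3(\log 3d)^6$. Earlier thresholds grow exponentially with $d$.
We also show that, for large $n$, some primitive divisor lies above a rational
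prime exceeding $n\exp(c\log n/\log\log n)$, where $c=c(d)>0$. This extends to
every degree the theorem by which Stewart settled Erd\H{o}s's conjecture on the
greatest prime factor of $2^n-1$. It applies to Lehmer--Pierce sequences, and to
the number of points over $\F_{q^n}$ of an abelian variety of any dimension.
\end{abstract}
\maketitle

\section{Introduction}

Let $\gamma$ be an algebraic number of degree $d$, neither zero nor a root of
unity, and consider the sequence
\begin{equation}\label{eqn:seq}
\gamma-1,\quad \gamma^2-1,\quad \gamma^3-1,\quad \dots.
\end{equation}
A prime ideal $\fp$ of $\Q(\gamma)$ is a \emph{primitive divisor} of
$\gamma^n-1$ if $\gamma$ is a $\fp$-adic unit whose order modulo $\fp$ is
exactly $n$. Schinzel \cite{Sch} proved that a primitive divisor exists as soon
as $n$ exceeds a number depending only on $d$. Stewart \cite{St77} showed that
one may take this number to be
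\[
\max\{2(2^d-1),\; e^{452}d^{67}\},
\]
and Bilu and Luca \cite{BL} obtained $\max\{2^{d+1},\,10^{30}d^9\}$. The second
term has thus been much reduced, but the exponential term has remained.

One may also ask how large the primes dividing \eqref{eqn:seq} must be.
For Lucas and Lehmer numbers, Stewart \cite{St13} proved that the greatest prime
factor of the $n$th term grows faster than any multiple of $n$. For general
$\gamma$, a primitive divisor gives only a rational prime greater than
$n^{1/d}$.

In this paper we remove the exponential term from the first result and the
restriction on $\gamma$ from the second.

\begin{thm}\label{thm:poly}
If
\begin{equation}\label{eqn:thresh}
n \geq 10^8\, d^3 (\log 3d)^6,
\end{equation}
then $\gamma^n-1$ has a primitive divisor. If moreover $S$ is a finite set of
rational primes and
\begin{equation}\label{eqn:S}
\varphi(n) > \sum_{p\in S}\bigl(2d(p+1)+3d^2(\log 3d)^3\bigr),
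\end{equation}
then it has a primitive divisor lying above a prime outside $S$.
\end{thm}

\begin{thm}\label{thm:large}
There are a number $c>0$ depending only on $d$, and a number $n_1$ depending
only on the field $\Q(\gamma)$, with the following property. For every
$n\geq n_1$, the number $\gamma^n-1$ has a primitive divisor lying above a
rational prime
\[
p> n\exp\left(\frac{c\log n}{\log\log n}\right).
\]
\end{thm}

Write $P(N)$ for the greatest prime factor of $N$.

\begin{cor}\label{cor}
Let $(u_n)$ be one of the following sequences:
\begin{enumerate}
\item[(a)] $u_n=\prod_i(\alpha_i^n-1)$, where the $\alpha_i$ are the roots of a
non-constant monic polynomial in $\Z[X]$, none of them zero or a root of unity;
\item[(b)] $u_n=\#A(\F_{q^n})$, where $A$ is a non-zero abelian variety over
$\F_q$.
\end{enumerate}
Then $P(u_n)>n\exp(c\log n/\log\log n)$ for some $c>0$ and all large $n$.
In particular $P(u_n)/n\to\infty$.
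\end{cor}

To our knowledge, no threshold polynomial in $d$ was known before, and
Theorem~\ref{thm:large} was known only in the cases of small degree listed in
Section~\ref{sec:history}. We do not determine the true order of the threshold.
It is more than linear. Indeed, for $n\geq 2$ let $\gamma$ be a root of
$2\Phi_n(X)-1$, where $\Phi_n$ is the cyclotomic polynomial. Then $\gamma$ has
degree at most $\varphi(n)$ and is not an algebraic integer, and $\gamma^n-1$
has no primitive divisor because $\Phi_n(\gamma)=1/2$.

Both problems come down to bounding how close $\gamma$ can be, $\fp$-adically,
to a root of unity $\zeta$ of order $n$. The usual tools fail at the following
two points.
\begin{enumerate}
\item[(I)] In Schinzel's argument one must control the primes $\fp$ dividing
$n$. The elementary estimate breaks down when the completion at $\fp$ contains
$\zeta$. The hypothesis $n>2(2^d-1)$ is there to exclude this case.
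\item[(II)] Bounds for $\fp$-adic linear forms in logarithms carry as a factor
the order of a subgroup of the residue field, which can be nearly $p^d$. For
Lucas and Lehmer numbers the relevant subgroup has order $O(p)$, and the primes
to be considered are essentially those congruent to $\pm1$ modulo $n$. Neither
statement holds in general.
\end{enumerate}
We get past both by using Frobenius. If $\gamma$ is close to $\zeta$, and $p$
does not divide $n$, then a conjugate of $\gamma$ is equally close to $\zeta^p$.
Eliminating $\zeta$ gives a number close to $1$ whose height is far smaller
than that of $\gamma^n$, provided that $p$ is small or that the two conjugates
are multiplicatively independent. Liouville's inequality is then enough. The
primes that remain are exactly of the kind that Stewart's method can treat.

The paper is organized as follows. Section~\ref{sec:history} reviews earlier
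work. Sections~\ref{sec:heights} and~\ref{sec:logs} fix notation and state the
results that we quote. In Section~\ref{sec:arch} we bound from below the
resultant of $\Phi_n$ and the minimal polynomial of $\gamma$.
Sections~\ref{sec:frobI} and~\ref{sec:frobII} bound the contributions to this
resultant of the small and the large primes respectively. The theorems and the
corollary are deduced in Section~\ref{sec:proofs}.

\section{History of the Two Problems}\label{sec:history}

For rational $\gamma$, Zsigmondy \cite{Zs} showed that a primitive divisor
exists for all $n>6$. Bilu, Hanrot and Voutier \cite{BHV} proved the analogous
statement for Lucas and Lehmer numbers with the sharp bound $n>30$. The results
for general $\gamma$ in \cite{Sch}, \cite{St77} and \cite{BL} compare a lower
bound for the norm of $\Phi_n(\gamma)$, obtained by Baker's method, with an upper
bound for its non-primitive part. We follow the same plan. The second assertion
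of Theorem~\ref{thm:poly} is a uniform version of a theorem of Baker, Ih and
Rumely \cite{BIR}, which says that only finitely many roots of unity are
$S$-integral with respect to $\gamma$.

\medskip

Erd\H{o}s conjectured in 1965 that $P(2^n-1)/n\to\infty$. Stewart \cite{St13}
proved this, and its analogue for Lucas and Lehmer numbers, with the lower bound
$n\exp(\log n/(104\log\log n))$. His idea was to introduce many auxiliary
logarithms into a $\fp$-adic linear form and then apply an estimate of Yu
\cite{Yu}. We use that idea in Proposition~\ref{prop:dep}. Bilu, Gun and Hong
\cite{BGH} gave an explicit and uniform version for $\gamma$ rational, or
quadratic of norm $\pm 1$. Hong \cite{Hong} treated all quadratic $\gamma$, and
Bilu, Hong and Luca \cite{BHL} proved Corollary~\ref{cor}(b) for elliptic curves.
The sequences in Corollary~\ref{cor}(a) are those that Lehmer \cite{Le},
following Pierce, studied as a source of large primes.

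The $abc$ conjecture leads to stronger bounds for the greatest prime factor;
see \cite{MW}. Proofs of inequalities of $abc$ type have recently been announced
in preprints, as reported in \cite{Pa} and \cite{EIP}. We make no use of them.

The comparison of $\gamma^p$ with the conjugates of $\gamma$ goes back to
Dobrowolski \cite{Do}, and the resultant in Lemma~\ref{lem:frob} is of the kind
he introduced. For related questions on $p$-adic approximation by roots of
unity, see Tate and Voloch \cite{TV}.

\section{Heights and Resultants}\label{sec:heights}

The following notation is used throughout.

\medskip
\begin{tabular}{ll}
$\hrm$ & the absolute logarithmic height,\\
$F=a\prod_{i=1}^d(X-\gamma_i)$ & the minimal polynomial of $\gamma$ over $\Z$, with $a>0$,\\
$m$ & $d\hrm(\gamma)=\log a+\sum_i\log\max\{1,|\gamma_i|\}$,\\
$\omega(n)$ & the number of distinct prime factors of $n$,\\
$R_n$ & the positive integer $|\Res(F,\Phi_n)|=a^{\varphi(n)}\prod_i|\Phi_n(\gamma_i)|$,\\
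$R_n^*$ & the largest divisor of $R_n$ coprime to $n$.
\end{tabular}
\medskip

The product formula gives Liouville's inequality in the following form.

\begin{lem}\label{lem:liou}
Let $\xi\neq 1$ belong to a number field of degree $D$. In every complex
embedding, and for every prime ideal $\fp$ above $p$, we have
\[
-\log|\xi-1|\leq D(\hrm(\xi)+\log 2),\qquad
\ord_\fp(\xi-1)\log p\leq D(\hrm(\xi)+\log 2).
\]
\end{lem}

\begin{lem}\label{lem:vout}
We have $m\geq \frac12(\log 3d)^{-3}$.
\end{lem}
\begin{proof}
For $d\geq 2$, Voutier \cite{Vo} proves that $m>2(\log 3d)^{-3}$. For $d=1$ we
have $m\geq\log 2$.
\end{proof}

Let $p$ be a prime and let $v$ be the valuation on $\overline{\Q}_p$ with
$v(p)=1$. Write $v^+=\max\{0,v\}$ and $v^-=\min\{0,v\}$, and regard the
$\gamma_i$ as elements of $\overline{\Q}_p$. As $F$ is primitive, Gauss's lemma
gives
\begin{equation}\label{eqn:gauss}
v(a)+\sum_{i=1}^d v^-(\gamma_i)=0.
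\end{equation}
For every root of unity $\zeta$ we have $v^-(\gamma_i-\zeta)=v^-(\gamma_i)$.
Therefore
\begin{equation}\label{eqn:vR}
v(R_n)=\sum_{i=1}^d\sum_{\zeta}v^+(\gamma_i-\zeta),
\end{equation}
where $\zeta$ runs over the primitive $n$th roots of unity in $\overline{\Q}_p$.
With the same range for $\zeta$, put
\[
\delta_i=\max_\zeta v^+(\gamma_i-\zeta).
\]
We also fix a Frobenius automorphism $\sigma$ of $\overline{\Q}_p$ over $\Q_p$.
It preserves $v$, permutes the $\gamma_i$, and raises each root of unity of
order prime to $p$ to its $p$th power.

\begin{lem}\label{lem:prim}
If $p\mid R_n^*$, then $\gamma^n-1$ has a primitive divisor above $p$, and
$p^f\equiv 1\pmod n$ for some $f$ with $1\leq f\leq d$.
\end{lem}
\begin{proof}
By \eqref{eqn:vR}, some $\gamma_i$ has the same residue as a primitive $n$th
root of unity. This residue has order $n$, since $p\nmid n$. Take the prime
ideal defined by the embedding $\gamma\mapsto\gamma_i$, and let $f$ be its
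residue degree.
\end{proof}

\section{Linear Forms in Logarithms}\label{sec:logs}

We need one Archimedean and one $p$-adic estimate. The first is Th\'eor\`eme~3
of Laurent, Mignotte and Nesterenko \cite{LMN}, in the form quoted in \cite{Ya}.

\begin{lem}\label{lem:LMN}
Let $z$ be an algebraic number of degree $2D$ and absolute value $1$ that is not
a root of unity. Let $\log z$ be its principal logarithm, and let $b_1$, $b_2$
be positive integers. Put
\begin{align*}
A&=\max\{20,\;10.98\,|\log z|+2D\hrm(z)\},\\
H&=\max\left\{17,\;\frac{\sqrt D}{10},\;
D\left(\log\Bigl(\frac{b_1}{2A}+\frac{b_2}{68.9}\Bigr)+2.35\right)+5.03\right\}.
\end{align*}
Then $\log|b_2\log z-b_1\pi i|\geq -8.87AH^2$.
\end{lem}

The second is due to Yu \cite{Yu}. It is the version stated in
\cite[Section 3]{St13}, with all factors that are at most exponential in $k$
collected into $C^k$.

\begin{lem}\label{lem:Yu}
Let $M$ be a number field, and let $\fp$ be an unramified prime ideal of $M$
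above $p\geq 5$. Let $\alpha_0$ generate the group of roots of unity of
$2$-power order in $M$. Let $\alpha_1,\dots,\alpha_k\in M$ be multiplicatively
independent $\fp$-adic units such that
\[
[M(\sqrt{\alpha_0},\sqrt{\alpha_1},\dots,\sqrt{\alpha_k}):M]=2^{k+1},
\]
and let $g$ be the order of the group generated by $\alpha_0,\dots,\alpha_k$
modulo $\fp$. Let $b_1,\dots,b_k$ be integers, not all zero, and let
$B=\max\{3,|b_1|,\dots,|b_k|\}$. Then
\[
\ord_\fp(\alpha_1^{b_1}\cdots\alpha_k^{b_k}-1)\leq
C^k\max\left\{g\Bigl(\frac{k}{\log p}\Bigr)^k,\;\log p\right\}
\hrm(\alpha_1)\cdots\hrm(\alpha_k)\log B,
\]
where $C$ depends only on $[M:\Q]$.
\end{lem}

\section{A Lower Bound for the Resultant}\label{sec:arch}

In this section the $\gamma_i$ are complex numbers, and $n\geq 10^4$.

\begin{lem}\label{lem:dist}
Let $z$ be a conjugate of $\gamma$ or of $1/\gamma$ with $|z|\leq 1$, and let
$\zeta^n=1$. Then
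\[
\log|z-\zeta|\geq -10(m+35)d^2(\log n)^2.
\]
\end{lem}
\begin{proof}
Suppose first that $|z|<1$. Then $|z-\zeta|\geq(1-z\bar z)/2$. The number
$z\bar z$ has degree at most $d^2$ and height at most $2m/d$. So
Lemma~\ref{lem:liou} gives $\log|z-\zeta|\geq -2dm-(d^2+1)\log 2$, which is
more than we need.

Now suppose that $|z|=1$, so that $d\geq 2$. After complex conjugation we may
assume that $z=e^{i\vartheta}$ with $0<\vartheta<\pi$. Choose an even integer
$b$ with $|n\vartheta-b\pi|\leq\pi$. Then $0\leq b\leq n+1$ and
\[
n|z-\zeta|\geq|z^n-1|\geq\frac{2}{\pi}\,|n\vartheta-b\pi|.
\]
If $b=0$, then $|n\vartheta-b\pi|\geq|z-1|\geq 2^{-d}e^{-m}$ by
Lemma~\ref{lem:liou}. If $b>0$, we apply Lemma~\ref{lem:LMN} with $b_1=b$ and
$b_2=n$. Here $A\leq m+35$ and $H\leq d\log n$, so that
\[
\log|n\vartheta-b\pi|\geq-8.87(m+35)d^2(\log n)^2.
\]
In both cases the stated bound follows.
\end{proof}

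\begin{prop}\label{prop:size}
We have
\[
\log R_n\geq\varphi(n)m-10(m+35)d^3(\log n)^2-(2^{\omega(n)}+2)\,d\log n.
\]
\end{prop}
\begin{proof}
Let $z$ be as in Lemma~\ref{lem:dist}, and put $z'=(1-1/n)z$. For all $k\geq 1$
we have $1/n\leq|z'^k-1|\leq 2$. The formula
$\Phi_n(X)=\prod_{k\mid n}(X^k-1)^{\mu(n/k)}$ therefore gives
\[
\log|\Phi_n(z')|\geq-2^{\omega(n)}\log n.
\]
List the $n$th roots of unity as $\zeta_0,\dots,\zeta_{n-1}$ in order of
increasing angle with $z$. The angle between $\zeta_j$ and $z$ is at least
$\pi j/n$, so $|z-\zeta_j|\geq j/n$. Since $|z-z'|\leq 1/n$, we obtain
\[
\frac{|z'-\zeta_0|}{|z-\zeta_0|}\leq\frac{2}{|z-\zeta_0|},\qquad
\frac{|z'-\zeta_j|}{|z-\zeta_j|}\leq 1+\frac1j\quad(1\leq j<n).
\]
These upper bounds are all at least $1$, and their product is
$2n/|z-\zeta_0|$. Hence
\[
\log|\Phi_n(z)|\geq\log|z-\zeta_0|-(2^{\omega(n)}+2)\log n.
\]
We use this with $z=\gamma_i$ when $|\gamma_i|\leq1$. When $|\gamma_i|>1$ we use
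it with $z=1/\gamma_i$, together with
$|\Phi_n(\gamma_i)|=|\gamma_i|^{\varphi(n)}|\Phi_n(1/\gamma_i)|$. It remains to
apply Lemma~\ref{lem:dist} and to sum over $i$.
\end{proof}

\section{Frobenius I: Small Primes}\label{sec:frobI}

We return to the $p$-adic notation of Section~\ref{sec:heights}. The point of
the next lemma is that the size of the residue field does not appear in it.

\begin{lem}\label{lem:frob}
Let $q=p^k$ be the exact power of $p$ dividing $n$, where $k\geq 0$. Then
\begin{enumerate}
\item[(i)] $v(R_n)\leq dk+\delta_1+\dots+\delta_d$;
\item[(ii)] $(\delta_1+\dots+\delta_d)\log p\leq dq(p+1)m+d^2\log 2$;
\item[(iii)] if $\varphi(q)>d$, then $\delta_i\leq 1$ for every $i$.
\end{enumerate}
\end{lem}
\begin{proof}
For each $i$ choose a primitive $n$th root of unity $\zeta_i$ with
$v^+(\gamma_i-\zeta_i)=\delta_i$.

If $\zeta$ is another primitive $n$th root of unity, the ultrametric inequality
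gives $v^+(\gamma_i-\zeta)\leq v(\zeta_i-\zeta)$. The sum of $v(\zeta_i-\zeta)$
over all $n$th roots of unity $\zeta\neq\zeta_i$ is $v(n)=k$. So (i) follows
from \eqref{eqn:vR}.

For (ii), consider the rational number
\[
N=a^{dq(p+1)}\prod_{i,j=1}^d\bigl(\gamma_j^{q}-\gamma_i^{pq}\bigr).
\]
It is not zero, because $\gamma_j^q$ and $\gamma_i^{pq}$ have different heights.
By \eqref{eqn:gauss},
\begin{equation}\label{eqn:vN}
v(N)=\sum_{i,j}\Bigl(v(\gamma_j^q-\gamma_i^{pq})
-q\,v^-(\gamma_j)-pq\,v^-(\gamma_i)\Bigr),
\end{equation}
and every summand is non-negative. The same holds for the valuation attached to
any other prime, so $N$ is an integer. Estimating its factors in the complex
numbers, we get
\[
\log|N|\leq dq(p+1)m+d^2\log 2.
\]
Now suppose that $\delta_i>0$, and let $\gamma_j=\sigma\gamma_i$. The order of
$\zeta_i^q$ is prime to $p$, so $\sigma(\zeta_i^q)=\zeta_i^{pq}$. It follows that
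\[
v(\gamma_j^q-\zeta_i^{pq})\geq\delta_i
\qquad\text{and}\qquad
v(\gamma_i^{pq}-\zeta_i^{pq})\geq\delta_i.
\]
The summand of \eqref{eqn:vN} indexed by $(i,j)$ is thus at least $\delta_i$.
Hence $v(N)\geq\sum_i\delta_i$, and this proves (ii).

The difference of two distinct roots of unity has valuation at most $1$. If
$\delta_i>1$, Krasner's lemma therefore shows that $\zeta_i\in\Q_p(\gamma_i)$.
This field then contains a root of unity of order $q$, whose degree over $\Q_p$
is $\varphi(q)$. So $\varphi(q)\leq d$, which proves (iii).
\end{proof}

\begin{prop}\label{prop:primpart}
If $n$ satisfies \eqref{eqn:thresh}, then
\[
\log R_n^*\geq\frac{\varphi(n)m}{2}\geq\frac{nm}{4\log n}.
\]
\end{prop}
\begin{proof}
We shall use the elementary inequalities
\[
\omega(n)\leq\tfrac32\log n,\qquad 2^{\omega(n)}\leq 5n^{1/4},\qquad
\varphi(n)\geq\frac{n}{\omega(n)+1}\geq\frac{n}{2\log n}.
\]
The second holds because $\prod_{p<16}2p^{-1/4}<5$.

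Let $p\mid n$, and let $q=p^k$ be as in Lemma~\ref{lem:frob}. If
$\varphi(q)>d$, then $v(R_n)\leq d(k+1)$. If $\varphi(q)\leq d$, then
$q\leq 2d$ and $p+1\leq 3d$, and so
\[
v(R_n)\log p\leq dk\log p+6d^3m+d^2.
\]
Summing over the primes that divide $n$, we find that
\[
\log(R_n/R_n^*)\leq 2d\log n+\omega(n)(6d^3m+d^2)\leq(9m+4)d^3\log n.
\]
As $\log n\geq 9$, Proposition~\ref{prop:size} now gives
\[
\log R_n^*\geq\varphi(n)m-11(m+35)d^3(\log n)^2-5dn^{1/4}\log n.
\]
Put $L=\log 3d$. By Lemma~\ref{lem:vout} we have $1/m\leq 2L^3$, whence
\[
\frac{\log R_n^*}{m}\geq\varphi(n)-781d^3L^3(\log n)^2-10dL^3n^{1/4}\log n.
\]
Each of the two subtracted terms is at most $\varphi(n)/4$, provided that
\[
\frac{n}{(\log n)^3}\geq 6248\,d^3L^3
\qquad\text{and}\qquad
\frac{n^{3/4}}{(\log n)^2}\geq 80\,dL^3.
\]
The left-hand sides increase with $n$ in the range \eqref{eqn:thresh}, so it is
enough to evaluate them at $10^8d^3L^6$. The logarithm of this number is at most
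$18L$. The left-hand sides are therefore at least $17000\,d^3L^3$ and
$3000\,d^{9/4}L^{5/2}$ respectively. Since $L^{1/2}\leq 2d$, both conditions
hold.
\end{proof}

\section{Frobenius II: Large Primes}\label{sec:frobII}

Lemma~\ref{lem:frob}(ii) gives nothing once $p$ is as large as $n$, and we now
treat that range. Let $M$ be the Galois closure of $\Q(\gamma)$, and let $w$ be
the number of roots of unity in $M$. Both $[M:\Q]$ and $w$ are bounded in terms
of $d$. From here on, constants implied by $\ll$ depend only on $d$, and $n$ is
assumed to be sufficiently large in terms of $M$. By Lemma~\ref{lem:vout}, every
element of $M^*$ that is not a root of unity has height $\gg 1$.

Let $p\mid R_n^*$. By Lemma~\ref{lem:prim} we have $p>n^{1/d}$, so $p$ is large
too; in particular it is unramified in $M$. Embed $M$ in $\overline{\Q}_p$, and
let $\fp$ be the corresponding prime ideal. On $M$ we then have $v=\ord_\fp$,
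and $\sigma$ restricts to the Frobenius automorphism at $\fp$.

Fix an index $i$ with $\delta_i>0$, and write $\beta=\gamma_i$ and
$\delta=\delta_i$. There is a primitive $n$th root of unity $\zeta$ such that
\begin{equation}\label{eqn:close}
v(\beta/\zeta-1)=v(\sigma\beta/\zeta^p-1)=\delta.
\end{equation}
We distinguish two cases.

\begin{prop}\label{prop:indep}
If $\beta$ and $\sigma\beta$ are multiplicatively independent, then
\[
\delta\log p\ll m\sqrt n.
\]
\end{prop}
\begin{proof}
By the box principle there are integers $r$ and $s$, not both zero, with
$|r|,|s|\leq\sqrt n$ and $r+sp\equiv 0\pmod n$. Put
$\xi=\beta^r(\sigma\beta)^s$. Then $\xi\neq 1$ and
$\hrm(\xi)\leq 2\sqrt n\hrm(\gamma)$. Since $\zeta^{r+sp}=1$, it follows from
\eqref{eqn:close} that $v(\xi-1)\geq\delta$. Now apply Lemma~\ref{lem:liou}.
\end{proof}

\begin{prop}\label{prop:dep}
If $\beta$ and $\sigma\beta$ are multiplicatively dependent, then $n$ divides
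$w(p-1)$ or $w(p+1)$, and
\[
\delta\log p\leq mp\exp\left(-\frac{c_1\log n}{\log\log n}\right),
\]
where $c_1>0$ depends only on $d$.
\end{prop}
\begin{proof}
The numbers $\beta$ and $\sigma\beta$ have the same positive height. Their
dependence therefore means that $\sigma\beta/\beta^{\eps}$ is a root of unity
for some $\eps\in\{1,-1\}$. Let $\Gamma$ be the group of $\fp$-adic units
$\eta\in M$ for which $\sigma\eta/\eta^\eps$ is a root of unity. It contains
$\beta$ and the roots of unity in $M$. As $\sigma\eta\equiv\eta^p\pmod\fp$, we
have
\begin{equation}\label{eqn:order}
\eta^{w(p-\eps)}\equiv 1\pmod\fp\qquad\text{for all }\eta\in\Gamma.
\end{equation}
The order of $\beta$ modulo $\fp$ is $n$, so $n\mid w(p-\eps)$. In particular
$p\gg n$.

Next we construct many elements of $\Gamma$ of small height. Let $k\leq\log p$
be an integer that is large in terms of $M$; it will be chosen below. The
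rational primes that split completely in the Hilbert class field of $M$ have
positive density. Hence there are $k$ of them, say $\ell_1,\dots,\ell_k$, below
$k^2$, and they are different from $p$. For each $j$ let $\pi_j$ generate a prime
ideal of $M$ above $\ell_j$. By Dirichlet's unit theorem we may choose $\pi_j$ so
that $[M:\Q]\hrm(\pi_j)-\log\ell_j$ is bounded in terms of $M$.

Let $f$ be the order of $\sigma$ on $M$. If $\eps=-1$ then $f$ is even, for
otherwise $\beta^2$ would be a root of unity. Put
\[
\eta_j=\prod_{t=0}^{f-1}(\sigma^t\pi_j)^{\eps^t}\qquad(1\leq j\leq k).
\]
Then $\sigma\eta_j=\eta_j^\eps$, so $\eta_j\in\Gamma$, and
$\hrm(\eta_j)\leq 3\log k$. The valuation of $\eta_j$ is $1$ at $(\pi_j)$, and is
$0$ at $(\pi_{j'})$ for $j'\neq j$. Let $\alpha_0$ be as in Lemma~\ref{lem:Yu};
it is not a square in $M$. Thus $\alpha_0,\eta_1,\dots,\eta_k$ are independent in
the $\F_2$-vector space $M^*/M^{*2}$.

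Write $\beta=\xi\theta^{2^s}$, where $\xi\in M$ is a root of unity, $\theta\in M$,
and $s\geq0$ is as large as possible. Then $\theta\in\Gamma$ and
$2^s\hrm(\theta)=\hrm(\gamma)$. By the choice of $s$, neither $\theta$ nor
$\alpha_0\theta$ is a square. After renumbering the $\eta_j$, we may therefore
assume that $\alpha_0,\theta,\eta_2,\dots,\eta_k$ are independent in
$M^*/M^{*2}$. Set
\[
\alpha_1=\frac{\theta}{\eta_2\cdots\eta_k},\qquad
\alpha_j=\eta_j\quad(2\leq j\leq k),\qquad b=2^swn.
\]

The numbers $\alpha_0,\dots,\alpha_k$ are again independent modulo squares, which
is the degree condition of Lemma~\ref{lem:Yu}. It also implies that
$\alpha_1,\dots,\alpha_k$ are multiplicatively independent. For otherwise a
product of them with coprime exponents would be a root of unity, and every root
of unity in $M$ is a power of $\alpha_0$ times a square. All the $\alpha_j$ lie
in $\Gamma$, so \eqref{eqn:order} gives $g\leq w(p+1)$. Moreover
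$\alpha_1^b\cdots\alpha_k^b=\beta^{wn}$, and $v(\beta^{wn}-1)\geq\delta$ by
\eqref{eqn:close}. Finally,
\[
\hrm(\alpha_1)\log b\leq(\hrm(\theta)+3k\log k)\log(2^swn)
\ll (k\log k)\,2^s\hrm(\theta)\log n\ll(k\log k)\,m\log n.
\]
Lemma~\ref{lem:Yu} now yields
\[
\delta\leq(C_1\log k)^k
\max\left\{p\Bigl(\frac{k}{\log p}\Bigr)^k,\;\log p\right\}m\log n,
\]
where $C_1\geq 1$ depends only on $d$. We choose
\[
k=\left\lfloor\frac{\log p}{3C_1\log\log p}\right\rfloor.
\]
Then $C_1k\log k\leq\frac13\log p$, while $(3C_1\log k)^k\log p\leq p$ for large
$p$. Hence $\delta\leq 3^{-k}pm\log n$. As $p\gg n$, the proposition follows with
$c_1=1/(6C_1)$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:poly} and~\ref{thm:large}}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Proposition~\ref{prop:primpart} shows that $R_n^*>1$, and Lemma~\ref{lem:prim}
then provides a primitive divisor. Suppose that all the prime factors of $R_n^*$
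belong to $S$. Apply parts (i) and (ii) of Lemma~\ref{lem:frob} with $q=1$, and
then Lemma~\ref{lem:vout}. This gives
\[
\frac{\varphi(n)m}{2}\leq\log R_n^*
\leq m\sum_{p\in S}\bigl(d(p+1)+(2\log 2)\,d^2(\log 3d)^3\bigr),
\]
which contradicts \eqref{eqn:S}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
Let $c=c_1/3$ and $Y=\exp(c\log n/\log\log n)$. By Lemma~\ref{lem:prim} it is
enough to show that $R_n^*$ has a prime factor greater than $nY$. Suppose that it
has none. By Lemma~\ref{lem:frob}(i), $\log R_n^*$ is at most the sum of
$\delta_i\log p$ over all pairs $(p,i)$ with $p\mid R_n^*$ and $\delta_i>0$.

The congruence $x^f\equiv 1\pmod n$ has at most $2f^{\omega(n)}$ solutions. By
Lemma~\ref{lem:prim}, the number of pairs is therefore $\ll d^{\omega(n)}Y$,
which is at most $n^{1/4}$ for large $n$. So the pairs to which
Proposition~\ref{prop:indep} applies contribute $\ll mn^{3/4}$.

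For the other pairs, $p\equiv\pm1$ modulo $n/\gcd(n,w)$. Their number is thus
$\ll Y$, and by Proposition~\ref{prop:dep} each contributes at most
$m\cdot nY\cdot Y^{-3}$. Comparing with Proposition~\ref{prop:primpart}, we
obtain
\[
\frac{n}{\log n}\ll n^{3/4}+\frac{n}{Y}.
\]
This is false for large $n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
In case (a), take $\gamma=\alpha_1$. The integer $u_n$ is not zero, and it is
divisible by every rational prime that lies below a primitive divisor of
$\gamma^n-1$. So Theorem~\ref{thm:large} applies. Case (b) is an instance of (a).
Indeed, by Weil's theorem $\#A(\F_{q^n})=\prod_i(\alpha_i^n-1)$, where the
$\alpha_i$ are the $2\dim A$ roots of the characteristic polynomial of Frobenius,
and these have absolute value $\sqrt q$.
\end{proof}

\end{document}
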